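\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\bs}{\backslash}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}

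\begin{document}
\title[Limit sets and regular foliations]{Limit sets and regular holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A regular holomorphic foliation on a compact complex surface is transversely
projective outside a curve. We show that this fails for regular foliations of
codimension one in every higher dimension. There are counterexamples on
threefolds with no hypersurfaces and with any finitely presented fundamental
group. In dimension six there are counterexamples with all leaves dense whose
holonomy contains any prescribed germ $\lambda z+z^2$ with $|\lambda|=1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper, a \emph{foliation} is holomorphic and of codimension one. It is
\emph{regular} if it has no singular points, so that it is locally given by the
fibers of a submersion. Regular foliations on compact complex manifolds are
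scarce. Ghys~\cite{Ghys} studied them on homogeneous manifolds and classified
them on the K\"ahler ones, and Brunella~\cite{Brunella} classified them on all
compact surfaces. The standard examples are fibrations over curves, linear
foliations of tori, suspensions, turbulent foliations, and the natural foliations
of Hopf and Inoue surfaces and of quotients of polydiscs and of $\SL_2(\CC)$.

All of these have a simple transverse geometry. A \emph{transverse projective
structure} is an atlas of local submersions to $\PP^1$ which define the foliation
and which differ locally by M\"obius transformations. We call a foliation of a
connected manifold \emph{transversely projective with singularities} if it has
such a structure outside some proper closed analytic subset. No condition is
imposed along that subset, so this is implied by the usual definition in terms of
meromorphic $1$-forms~\cite{CLLPT}. Brunella's classification shows that every
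regular foliation of a compact surface has this property; see~\cite{FMP}.
Biswas--Dumitrescu~\cite{BD} found regular foliations of surfaces for which the
singularities of the structure cannot be removed, and
Fazoli--Melo--Pereira~\cite{FMP} described all such examples.

A basic question for the classification is whether every regular foliation of a
compact complex manifold is transversely projective with singularities. To our
knowledge, this has been open in every dimension greater than two. The most
general positive result we know for non-algebraic manifolds is due to
Cerveau--Lins Neto--Loray--Pereira--Touzet~\cite[Corollary~1.2]{CLLPT}: if some
meromorphic vector field is generically transverse to a foliation, then the
foliation is transversely projective with singularities or is pulled back from the
algebraic reduction. Our first theorem answers the question negatively in the
lowest possible dimension.

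\begin{theorem}\label{t:main}
Let $\Pi$ be a finitely presented group and let $r\geq3$. There is a compact
connected complex threefold $X$ with a regular foliation $\cF$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cF$ is not transversely projective with singularities.
\item $\cF$ has exactly $r$ minimal sets, each of which is locally the product of
a Cantor set and a ball. Every other leaf is the complement of $r$ Cantor sets in
a complex two-torus, and accumulates on all of the minimal sets.
\item $X$ contains no compact complex hypersurface. In particular, its algebraic
dimension is zero.
\item $\pi_1(X)\simeq\Pi$.
\end{enumerate}
\end{theorem}

Thus the hypothesis on vector fields in \cite{CLLPT} cannot be replaced by
regularity of the foliation. Part (iv) also recovers the theorem of
Taubes~\cite{Taubes} that every finitely presented group is the fundamental group
of a compact complex threefold. The trivial group is of particular interest. By a
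theorem of Haefliger~\cite{Haefliger}, a closed simply connected manifold has no
real analytic foliation of real codimension one. In the holomorphic setting,
simple connectivity does not even force a compact leaf.

\begin{corollary}\label{c:all}
For every $n\geq3$, there is a simply connected compact complex manifold of
dimension $n$ with a regular foliation which has no compact leaf and is not
transversely projective with singularities.
\end{corollary}

The foliations in Theorem~\ref{t:main} still have transverse projective structures
on a dense open union of leaves, and each of their holonomy germs is conjugate to
a M\"obius germ. Our second theorem shows that these weaker properties can fail as
well.

\begin{theorem}\label{t:dense}
For every $\lambda\in\CC$ with $|\lambda|=1$, there is a compact connected complex
manifold $M$ of dimension six with a regular foliation $\cF$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
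\item Every leaf of $\cF$ is dense.
\item $\cF$ is not transversely projective with singularities, and it has no
transverse projective structure on any nonempty open union of leaves.
\item The holonomy of some loop in a leaf is conjugate to the germ of
$z\mapsto\lambda z+z^2$ at the origin.
\end{enumerate}
\end{theorem}

In particular, Cremer germs, which are formally but not analytically linearizable
\cite[Section~11]{Milnor}, occur in the holonomy of regular foliations on compact
complex manifolds.

For foliations of real manifolds which are only transversely holomorphic, examples
are easily made by cutting and pasting; see Ghys--G\'omez-Mont--Saludes~\cite{GGS}.
The difficulty is to do this while keeping a complex structure on the ambient
manifold. We use the following observation. The bundle of affine connections of a
compact Riemann surface $C$ depends only on the complex structure of $C$, but each
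uniformization of $C$ by a Kleinian group places a copy of the limit set in every
fiber. This compact set can be removed and replaced holomorphically by a different
one. Since the operation takes place in an arbitrarily small neighborhood of the
compact set, it can be performed for several incompatible uniformizations at once.

\subsection{Outline}
Section~\ref{s:prelim} contains two elementary lemmas. In Section~\ref{s:surgery},
we construct the surgery just described. Its local model is a quotient of a domain
of discontinuity, of the same kind as the compactifications of
$\Gamma\bs\SL_2(\CC)$ studied by Guillot~\cite{Guillot}; see also \cite{GW}. The
closest earlier gluing operations that we know are Kato's connected sum along
lines~\cite{Kato} and the turbulization of elliptic fibrations~\cite{Ghys,Brunella}.

In Section~\ref{s:tori}, we construct a torus fibration over $C$ with room for any
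number of surgeries. This is a version with finite monodromy of the threefolds of
Blanchard~\cite{Blanchard} and Calabi~\cite{Calabi}, whose periods run along a
twistor conic; see \cite{Catanese}. Theorem~\ref{t:main} and
Corollary~\ref{c:all} are proved in Section~\ref{s:threefolds}, using Schottky
groups.

In Section~\ref{s:dense}, we apply the surgery inside the leaves, using a Fuchsian
group. It then acts as a holomorphic connected sum along closed transversals.
Joining two transversely projective foliations by the map $z\mapsto cz^2$ proves
Theorem~\ref{t:dense}. Some remaining problems are collected in
Section~\ref{s:questions}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transverse structures and thin sets}\label{s:prelim}
Recall that two projective structures on a Riemann surface differ by a holomorphic
quadratic differential, computed by the Schwarzian derivative. In particular,
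$\PP^1$ has only one projective structure.

\begin{lemma}\label{l:schwarz}
Let $W$ be a complex manifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $f:W\to R$ be a surjective holomorphic submersion with connected fibers
onto a Riemann surface. Every transverse projective structure for the foliation by
fibers is pulled back from a projective structure on $R$.
\item Let $\cF$ be a regular foliation of $W$, and let $S\subset W$ be a closed
analytic subset containing no leaf. Every transverse projective structure on
$W\setminus S$ extends to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be a coordinate on a disc $\Delta\subset R$. A chart of the transverse
structure is locally of the form $\varphi(t\circ f)$, and the Schwarzian
derivative $\{\varphi,t\}$ does not depend on the chart. It is therefore a
holomorphic function on $f^{-1}(\Delta)$ which is locally constant on the fibers.
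Since the fibers are connected, it is a holomorphic function $q(t)$. The solutions
of $\{\varphi,t\}=q(t)$ define the required structure on $R$. This proves (i).

For (ii), consider a flow box $\Delta\times\mathbb B$, where $\mathbb B$ is a
ball. By the identity theorem along the leaves, $S$ contains no plaque. Hence
$(\Delta\times\mathbb B)\setminus S\to\Delta$ is surjective with connected fibers,
and (i) extends the structure over the box. Two extensions agree on an overlap,
since their Schwarzian derivatives agree on a dense set.
\end{proof}

\begin{definition}
A closed subset of a complex manifold is \emph{thin} if it is a nowhere dense
subset of a locally closed smooth complex hypersurface.
\end{definition}

\begin{lemma}\label{l:thin}
If $A$ is a thin subset of a connected complex manifold $W$, then $W\setminus A$
is connected and $\pi_1(W\setminus A)\to\pi_1(W)$ is an isomorphism.
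\end{lemma}

\begin{proof}
Let $S$ be the hypersurface containing $A$. By transversality, a path with
endpoints outside $A$ can be moved off $A$. This gives connectedness and
surjectivity. Similarly, a disc with boundary outside $A$ can be made transverse
to $S$ near $A$, and it then meets $A$ at finitely many points of the disc. Near
each of them, choose coordinates with $S=\{z_1=0\}$. A small local change of the
other coordinates of the disc moves the intersection point along $S$ and creates
no new intersections. Since $A$ is nowhere dense in $S$, the point can be moved
off $A$. This gives injectivity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Surgery along limit sets}\label{s:surgery}
Fix an integer $m\geq1$. We will take $m=1$ for Theorem~\ref{t:main} and $m=3$ for
Theorem~\ref{t:dense}.

\subsection{The bundle of affine connections}
Let $R$ be a Riemann surface. To each local coordinate $t$ associate fiber
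coordinates $(u,w)\in\CC\times\CC^m$. Under a change of coordinate
$\widetilde t=h(t)$, let them transform by
\begin{align}\label{e:cocycle}
 \widetilde u=\frac1{h'(t)}\left(u-\frac{h''(t)}{2h'(t)}\right),\qquad
 \widetilde w=\frac{w}{h'(t)}.
\end{align}
The chain rule shows that this is a cocycle. The coordinate $u$ defines the bundle
of affine connections $\cA_R\to R$, and the pair $(u,w)$ defines
\begin{align*}
 E_R=\cA_R\times_R K_R^{\oplus m}.
\end{align*}
This is an affine bundle whose bundle of translations is $K_R^{\oplus(m+1)}$. We
write $\overline{\cA}_R$ and $\overline E_R$ for the fiberwise projective closures.
These bundles are natural with respect to local biholomorphisms of Riemann
surfaces.

Put $G=\PSL_2(\CC)$, $E=E_{\PP^1}$ and $\overline E=\overline E_{\PP^1}$, and
denote the projection to $\PP^1$ by $t$. Every $h\in G$ satisfies
\begin{align*}
 \frac1{h(x)-h(t)}=\frac1{h'(t)}\left(\frac1{x-t}-\frac{h''(t)}{2h'(t)}\right).
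\end{align*}
Hence the substitution $u=1/(x-t)$ identifies $\cA_{\PP^1}$ equivariantly with the
set of pairs $(t,x)$ of distinct points of $\PP^1$. We accordingly write points of
$E$ as $(t,x,w)$.

Let $\cH^3$ be hyperbolic three-space, and let
$\overline{\cH}^3=\cH^3\cup\PP^1$ be its compactification.

\begin{lemma}\label{l:mu}
There is a continuous $G$-equivariant map $\mu:\overline E\to\overline{\cH}^3$ such
that, for $x\in\PP^1$, the set $\mu^{-1}(x)$ is the union of
$\{(t,x,0):t\neq x\}$ and the hyperplane at infinity in the fiber over $x$.
\end{lemma}

\begin{proof}
Let $B\subset G$ be the stabilizer of $0$. Its elements are the maps
$h(t)=t/(a+bt)$ with $a\neq0$. By \eqref{e:cocycle}, they act on the fiber of $E$
over $0$ by
\begin{align}\label{e:borel}
 (u,w)\longmapsto(au+b,aw).
\end{align}
Use the upper half-space model of $\cH^3$ with boundary coordinate $u=1/x$ and
height $y$, so that the point at infinity is $x=0$. In this model, $B$ acts by
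$(u,y)\mapsto(au+b,|a|y)$. Set
\begin{align*}
 \mu(u,w)=(u,|w|),
\end{align*}
and send the hyperplane at infinity to the point at infinity. This is a continuous
$B$-equivariant map $\PP^{m+1}\to\overline{\cH}^3$. It extends uniquely to a
$G$-equivariant map on $\overline E=G\times_B\PP^{m+1}$. The description of
$\mu^{-1}(x)$ holds in the fiber over $0$, and hence everywhere.
\end{proof}

\subsection{The local model}\label{ss:model}
Let $\Gamma\subset G$ be either a Schottky group of rank at least two or a
torsion-free cocompact Fuchsian group. Let $\Lambda\subset\PP^1$ be its limit set,
and put
\begin{align*}
 \Omega=\PP^1\setminus\Lambda,\qquad C=\Gamma\bs\Omega.
\end{align*}
We use the following standard facts; see \cite{Maskit}. The action of $\Gamma$ on
$\cH^3\cup\Omega$ is free, properly discontinuous and cocompact. The closure of
every orbit in $\PP^1$ contains $\Lambda$. In the Schottky case, $\Lambda$ is a
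Cantor set and $C$ is a compact connected Riemann surface. In the Fuchsian case,
$\Lambda$ is a circle and $C$ has two compact components. The covering
$\Omega\to C$ gives $C$ a projective structure, which we denote by
$\mathfrak p_\Gamma$.

Define
\begin{align*}
 \widetilde A=\{(t,x,0)\in E:x\in\Lambda\},\qquad
 Q=\Gamma\bs(E\setminus\widetilde A).
\end{align*}
By naturality, $E_C=\Gamma\bs t^{-1}(\Omega)$. Let $A\subset E_C$ be the image of
$\widetilde A\cap t^{-1}(\Omega)$. It is a bundle over $C$ with fiber $\Lambda$, so
it is compact. Both $\widetilde A$ and $A$ are thin, and so are their intersections
with the fibers of $E$ and $E_C$. Finally, let $J\subset Q$ be the image of
$t^{-1}(\Lambda)\setminus\widetilde A$. Then
\begin{align}\label{e:Q}
 Q=(E_C\setminus A)\sqcup J.
\end{align}
For a neighborhood $U$ of $A$ in $E_C$, we write
\begin{align*}
 U'=(U\setminus A)\cup J\subset Q.
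\end{align*}

\begin{proposition}\label{p:model}
With this notation, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q$ is a complex manifold with universal cover $E\setminus\widetilde A$, and
$J$ is compact and nowhere dense.
\item If the neighborhood $U$ is open, then $U'$ is open. If $U$ is compact, then
$U'$ is compact.
\item The fibers of $t$ define a regular foliation of $Q$, whose leaves in
$E_C\setminus A$ are the fibers over $C$. The set $J$ is a union of leaves, and it
lies in the closure of every leaf.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\mu$ is equivariant and proper. Therefore $\Gamma$ acts freely, properly
discontinuously and cocompactly on the open set $\mu^{-1}(\cH^3\cup\Omega)$, and the
quotient $\overline Q$ is a compact complex manifold. By Lemma~\ref{l:mu}, this open
set is obtained from $\overline E$ by removing $\widetilde A$ and the hyperplanes at
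infinity over $\Lambda$. Thus $Q$ is open in $\overline Q$, and
\begin{align*}
 \overline Q=(\overline E_C\setminus A)\sqcup J,
\end{align*}
where the first piece is open and dense. Since $E$ is an affine bundle over
$\PP^1$, Lemma~\ref{l:thin} shows that $E\setminus\widetilde A$ is simply
connected. This proves (i).

We have $\overline Q\setminus U'=\overline E_C\setminus U$. This set is compact if
$U$ is open, and it is open if $U$ is compact. This proves (ii).

The map $t:E\setminus\widetilde A\to\PP^1$ is a surjective submersion, and its
fibers are connected by Lemma~\ref{l:thin}. Hence the preimage of a leaf of $Q$ is
the preimage under $t$ of a $\Gamma$-orbit. Since $t$ is open and the closure of
the orbit contains $\Lambda$, the closure of the leaf contains $J$.
\end{proof}

The next lemma says that any neighborhood of $J$ remembers the uniformization.

\begin{lemma}\label{l:rigid}
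Let $U$ be an open neighborhood of $A$, and let $\mathfrak p$ be a projective
structure on $C$. If the pullback of $\mathfrak p$ to $U\setminus A$ extends to a
transverse projective structure on $U'$, then $\mathfrak p=\mathfrak p_\Gamma$.
\end{lemma}

\begin{proof}
The difference $\mathfrak p-\mathfrak p_\Gamma$ lifts to a holomorphic quadratic
differential $q$ on $\Omega$. Given $t_0\in\Lambda$, choose a holomorphic section
of $t:E\setminus\widetilde A\to\PP^1$ over a disc around $t_0$. After shrinking the
disc, its image in $Q$ lies in the open set $U'$. The transverse structure
restricts to a projective structure on the disc, whose difference from the standard
one extends $q$. Since $\Omega$ is dense, these local extensions agree. We obtain a
holomorphic quadratic differential on $\PP^1$, which must vanish.
\end{proof}

\subsection{The surgery}

\begin{proposition}\label{p:surgery}
Let $Z$ and $T$ be compact complex manifolds, let $U$ be an open neighborhood of
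$A$ in $E_C$, and let $\psi:T\times U\to Z$ be a holomorphic open embedding. Then
\begin{align*}
 Z'=\bigl(Z\setminus\psi(T\times A)\bigr)\cup(T\times U'),
\end{align*}
glued by $\psi$ along $T\times(U\setminus A)$, is a compact complex manifold.
\end{proposition}

\begin{proof}
We are gluing two complex manifolds along an open subset, so it suffices to check
that $Z'$ is Hausdorff and compact. Let $Z_0$ be the Hausdorff space obtained from
$Z$ by collapsing the compact set $\psi(T\times A)$ to a point. Collapsing
$T\times J$ to the same point defines a map $Z'\to Z_0$. It is continuous: every
neighborhood of $T\times A$ contains a product $T\times U_1$ with $U_1\supset A$
open, and $U_1'$ is open by Proposition~\ref{p:model}(ii). This map separates any
two points which do not both lie in $T\times J$. Two points of $T\times J$ are
separated within the open set $T\times U'$.

Choose a compact neighborhood $U_2\subset U$ of $A$. Then $Z'$ is the union of the
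compact sets $Z\setminus\psi(T\times\operatorname{int}U_2)$ and $T\times U_2'$.
\end{proof}

We say that $Z'$ is obtained by \emph{surgery along $\psi$}. Here $Z$ need not be
connected. Surgeries along finitely many embeddings with disjoint images can be
performed one after another.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Torus fibrations from twistor conics}\label{s:tori}
In this section $m=1$, so that $E_C$ is a threefold. Let $C$ be a
non-hyperelliptic compact connected Riemann surface of genus $g\geq3$, with
universal cover $\widetilde C$. Put $\zeta=e^{\pi i/3}$, and let
$\chi:\pi_1(C)\to\langle\zeta\rangle$ be a nontrivial character. We will divide
$E_C$ by a family of lattices with monodromy determined by $\chi$. The monodromy is
needed only to control the fundamental group.

\begin{lemma}\label{l:prym}
There are nonzero holomorphic $1$-forms $\alpha,\beta$ on $\widetilde C$ with no
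common zero such that
\begin{align*}
 \gamma^*\alpha=\chi(\gamma)\alpha,\qquad
 \gamma^*\beta=\overline{\chi(\gamma)}\beta
 \qquad\text{for all }\gamma\in\pi_1(C).
\end{align*}
\end{lemma}

\begin{proof}
Such forms are sections of $K_C\otimes\eta$ and $K_C\otimes\eta^{-1}$, where $\eta$
is a nontrivial line bundle of degree zero. Each of these bundles has $g-1$
independent sections. By Riemann--Roch, $p$ is a base point of $K_C\otimes\eta$
exactly when $\eta\simeq\cO_C(p-p_1)$ for some point $p_1$, necessarily different
from $p$. If $p$ were also a base point of $K_C\otimes\eta^{-1}$, we would have
$2p\sim p_1+p_2$ for some $p_2$, and $C$ would be hyperelliptic. So the two finite
base loci are disjoint. Choose $\alpha\neq0$ which is nonzero at every base point
of $K_C\otimes\eta^{-1}$, and then choose $\beta$ which is nonzero at every zero of
$\alpha$.
\end{proof}

Write the quaternions as
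\begin{align*}
 \HH=\left\{\begin{pmatrix}a&b\\-\overline b&\overline a\end{pmatrix}
 :a,b\in\CC\right\},
\end{align*}
and let $L\subset\HH$ be the lattice defined by $a,b\in\ZZ[\zeta]$. Regard
$v=(\alpha,\beta)$ as a column vector. It is a nowhere-vanishing section of
$K_{\widetilde C}^{\oplus2}$. For any Hermitian metric on $K_C$ and any $q\in\HH$,
\begin{align}\label{e:norm}
 |qv|=|q|\,|v|,
\end{align}
and $|v|$ descends to a positive function on $C$. Thus $q\mapsto qv$ is a real
linear isomorphism from $\HH$ to every fiber of $K_{\widetilde C}^{\oplus2}$.
Moreover,
\begin{align*}
 \gamma^*(qv)=q\rho(\gamma)v,\qquad
 \rho(\gamma)=\diag\bigl(\chi(\gamma),\overline{\chi(\gamma)}\bigr),
\end{align*}
and $L\rho(\gamma)=L$. For each integer $n\geq1$, the holomorphic sections $nqv$
with $q\in L$ therefore form a local system of lattices in $K_C^{\oplus2}$. Let
$Z_n$ be the quotient of $E_C$ by the corresponding fiberwise translations. It is a
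compact complex threefold, and the projection $f:Z_n\to C$ is a holomorphic
submersion whose fibers are complex two-tori.

\begin{proposition}\label{p:tori}
The fibration $f:Z_n\to C$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The local biholomorphism $E_C\to Z_n$ is injective on any given compact set
if $n$ is sufficiently large.
\item All but countably many fibers contain no compact complex curve.
\item $\pi_1(Z_n)=L\rtimes\pi_1(C)$, where the second factor is the image of
$\pi_1(E_C)$, and $\gamma$ acts on $L$ by right multiplication by
$\rho(\gamma)^{\pm1}$, with the sign depending only on conventions.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{e:norm}, every nonzero lattice vector has length at least $n\min|v|$.
This proves (i). For (iii), note that a smooth section of the affine bundle $E_C$
is a homotopy equivalence $C\to E_C$, and that it projects to a section of the
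torus bundle $Z_n$.

To prove (ii), fix $c\in\widetilde C$ and use $q\mapsto nqv(c)$ to identify the
corresponding fiber with $\HH/L$, up to translation. Let $j$ be the unique
quaternion with $jv(c)=iv(c)$. It is a unit imaginary quaternion, and the complex
structure of the fiber is right multiplication by $j$. For an imaginary quaternion
$k$, consider the constant two-form $\omega_k(q,q')=\langle qk,q'\rangle$. Since
$\omega_k(q,qj)=|q|^2\langle k,j\rangle$, a compact complex curve $D$ in the fiber
satisfies
\begin{align*}
 \int_D\omega_k=\operatorname{area}(D)\,\langle k,j\rangle
 \qquad\text{for all }k.
\end{align*}
Hence the class of $D$ in $H_2(\HH/L,\ZZ)$ determines $j$, and only countably many
$j$ admit a curve. In turn, $j$ determines its eigenline
$[\alpha(c):\beta(c)]\in\PP^1$. The map $[\alpha:\beta]$ is nonconstant, because
$\alpha$ is not identically zero but has zeros, and $\beta$ does not vanish at
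them. Its fibers are therefore countable.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The threefolds}\label{s:threefolds}
We now prove Theorem~\ref{t:main} and Corollary~\ref{c:all}. We continue to take
$m=1$.

\subsection{The construction}
A \emph{cut system} on a closed oriented surface $C$ of genus $g$ is a set of $g$
disjoint simple closed curves with connected complement.

\begin{lemma}\label{l:cut}
There are a closed oriented surface $C$ of genus at least three, cut systems on $C$
with normal closures $N_1,\ldots,N_r\subset\pi_1(C)$, and a character
$\chi:\pi_1(C)\to\langle\zeta\rangle$ such that
\begin{align*}
 \pi_1(C)/N_1\cdots N_r\simeq\Pi,\qquad
 \zeta\in\chi(N_1),\qquad \chi(N_2)=1.
\end{align*}
In particular, $N_1\neq N_2$.
\end{lemma}

\begin{proof}
The group $\Pi$ is the fundamental group of a closed oriented smooth four-manifold.
By Gay--Kirby~\cite{GK}, this manifold has a trisection. Its diagram consists of
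three cut systems on a surface $C$ with $\pi_1(C)/N_1N_2N_3\simeq\Pi$;
see~\cite{AGK}. Take the connected sum of $C$ with a torus. Add the meridian $a$ of
the torus to the first system, and its longitude $b$ to the other two. This leaves
the quotient group unchanged. After doing this three times, the genus is at least
three. Using the last torus, put $\chi(\gamma)=\zeta^{\gamma\cdot b}$, where the
orientations are chosen so that $a\cdot b=1$. Then $\chi(a)=\zeta$ and
$\chi(N_2)=1$. For $k>3$, repeat the third cut system.
\end{proof}

Give $C$ a non-hyperelliptic complex structure. Koebe's retrosection theorem states
that, for any cut system on $C$, there is a Schottky group $\Gamma$ and a
biholomorphism $C\simeq\Gamma\bs\Omega$ for which the kernel of
$\pi_1(C)\to\Gamma$ is the normal closure of the cut system; see
\cite{Bers,Maskit}. Let $\Gamma_1,\ldots,\Gamma_r$ be the groups obtained in this
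way, and let $\Lambda_k,A_k,Q_k,J_k$ be the objects of Subsection~\ref{ss:model}
for $\Gamma_k$. All of the compact sets $A_k$ lie in the same threefold $E_C$.

Choose a smooth section $\sigma$ of $E_C$, and choose $R$ so large that the ball
bundle
\begin{align*}
 U=\{e\in E_C:|e-\sigma|<R\}
\end{align*}
contains every $A_k$. Write $U_k'=(U\setminus A_k)\cup J_k\subset Q_k$. Since the
canonical system of $C$ has no base points, there is a holomorphic section $s$ of
$K_C^{\oplus2}$ with $|s|>2R$ everywhere. The translates $U+ks$, for
$1\leq k\leq r$, are disjoint and relatively compact. By
Proposition~\ref{p:tori}(i), we can fix $n$ so that, with $Z=Z_n$, the maps
\begin{align*}
 \psi_k:U\longrightarrow Z,\qquad \psi_k(e)=[e+ks],
\end{align*}
are open embeddings with disjoint images. They commute with the projections to $C$.

Let $X$ be obtained from $Z$ by surgery along each $\psi_k$, using the group
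$\Gamma_k$ and taking $T$ to be a point. Thus
\begin{align*}
 X=Y\sqcup J_1\sqcup\cdots\sqcup J_r,\qquad
 Y=Z\setminus\bigcup_k\psi_k(A_k).
\end{align*}
By Proposition~\ref{p:surgery}, $X$ is a compact complex threefold. It is
connected, because $Y$ is connected and dense. The foliation of $Y$ by the fibers
of $f$ and the foliation of $U_k'$ from Proposition~\ref{p:model}(iii) agree on
$U\setminus A_k$. Together they define a regular foliation $\cF$ of $X$.

\subsection{The leaves}
By Lemma~\ref{l:thin}, the fibers $Y_c$ of $f:Y\to C$ are connected, so they are
leaves. Each is the complement of $r$ Cantor sets in the torus $Z_c$. Since $U_k'$
is open in $Q_k$, Proposition~\ref{p:model}(iii) shows that the closure of $Y_c$
contains every $J_k$, and that every leaf in $J_k$ is dense in $J_k$. Hence the
minimal sets are exactly $J_1,\ldots,J_r$. In the local coordinates $(t,u,w)$, the
set $J_k$ is given by $t\in\Lambda_k$. This proves Theorem~\ref{t:main}(ii).

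Since $\Lambda_k$ has no isolated points, a local holomorphic function which
vanishes on $J_k$ near one of its points vanishes identically there. Every leaf
closure contains some $J_k$, so
\begin{align}\label{e:noleaf}
 \text{no proper closed analytic subset of $X$ contains a leaf.}
\end{align}

\subsection{Transverse structures}
Suppose that $\cF$ has a transverse projective structure outside a proper closed
analytic subset. By \eqref{e:noleaf} and Lemma~\ref{l:schwarz}(ii), the structure
extends to $X$. By Lemma~\ref{l:schwarz}(i), its restriction to $Y$ is pulled back
from a projective structure $\mathfrak p$ on $C$. Lemma~\ref{l:rigid} now gives
\begin{align*}
 \mathfrak p_{\Gamma_1}=\mathfrak p=\mathfrak p_{\Gamma_2}.
\end{align*}
But the monodromy representation of $\mathfrak p_{\Gamma_k}$ has kernel $N_k$, and
$N_1\neq N_2$. This contradiction proves Theorem~\ref{t:main}(i).

\subsection{Hypersurfaces}
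We use Thullen's extension theorem~\cite{Thullen,RS} in the following form. If a
closed analytic curve in $\Delta\times\Delta^*$ has closure which is analytic near
one point of $\Delta\times\{0\}$, then its closure is analytic in the whole bidisc.

\begin{lemma}\label{l:extend}
The closure in $Z_c$ of a closed analytic curve $D\subset Y_c$ is an analytic
curve.
\end{lemma}

\begin{proof}
Near a point of $Z_c\setminus Y_c$ there are coordinates $(x,w)\in\Delta^2$ in which
the removed set is $(\Delta\cap\Lambda_k)\times\{0\}$. The closure of
$D\cap\{w\neq0\}$ is analytic near every point of
$(\Delta\setminus\Lambda_k)\times\{0\}$, so it is analytic in $\Delta^2$. The set
$\Delta\setminus\Lambda_k$ is connected, since $\Lambda_k$ is closed and totally
disconnected. Thus $D$ either contains $(\Delta\setminus\Lambda_k)\times\{0\}$ or
meets it in isolated points. The closure of $D$ in $\Delta^2$ is the closure of
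$D\cap\{w\neq0\}$, together with $\Delta\times\{0\}$ in the first case.
\end{proof}

Suppose that $S\subset X$ is a nonempty compact hypersurface. By \eqref{e:noleaf}, a
local submersion defining $\cF$ is nonconstant on $S$ near any smooth point of $S$,
and so it is an open map there. Since $\Lambda_k$ is nowhere dense, $S$ must meet
$Y$. For the same reason, $f(S\cap Y)$ contains a nonempty open subset of $C$. For
every $c$ in this subset, $S\cap Y_c$ is a nonempty closed analytic curve, so $Z_c$
contains a compact curve by Lemma~\ref{l:extend}. This contradicts
Proposition~\ref{p:tori}(ii). Finally, a nonconstant meromorphic function on $X$
would have a nonempty polar divisor. This proves Theorem~\ref{t:main}(iii).

\subsection{The fundamental group}
A radial stretching of the fibers gives a diffeomorphism $U\to E_C$ over $C$ which
is the identity near $A_k$. By \eqref{e:Q} and Proposition~\ref{p:model}(ii), it
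induces a diffeomorphism $U_k'\to Q_k$ which is the identity near $J_k$. Hence
$\pi_1(U_k')=\Gamma_k$. Lemma~\ref{l:thin} gives
\begin{align*}
 \pi_1(U\setminus A_k)=\pi_1(C),\qquad \pi_1(Y)=\pi_1(Z)=L\rtimes\pi_1(C).
\end{align*}
Over $E_C\setminus A_k$, the universal cover of $Q_k$ is the pullback of the
Schottky covering of $C$. So the map $\pi_1(U\setminus A_k)\to\pi_1(U_k')$ is
surjective with kernel $N_k$. Each $\psi_k$ is homotopic to the restriction of the
quotient map $E_C\to Z$. Applying van Kampen's theorem once for each $k$, we obtain
\begin{align*}
 \pi_1(X)\simeq\bigl(L\rtimes\pi_1(C)\bigr)\big/
 \langle\!\langle N_1,\ldots,N_r\rangle\!\rangle.
\end{align*}
Choose $\gamma\in N_1$ with $\chi(\gamma)=\zeta$. The commutators of $\gamma$ with
elements of $L$ form the subgroup $L(\rho(\gamma)^{\pm1}-1)$. Since
$\zeta-1=\zeta^2$ is a unit in $\ZZ[\zeta]$, this subgroup is all of $L$. Therefore
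\begin{align*}
 \pi_1(X)\simeq\pi_1(C)/N_1\cdots N_r\simeq\Pi.
\end{align*}
This completes the proof of Theorem~\ref{t:main}.

\begin{remark}
The threefold $X$ is not K\"ahler. Indeed, conjugate $\Gamma_1$ so that one of its
nontrivial elements fixes $0$ and $\infty$. Then $\{t=0,\ u=0,\ w\neq0\}$ projects
to an elliptic curve in $J_1$. By \eqref{e:borel}, the open subset $\{w\neq0\}$ of
$Q_1$ is isomorphic to $\Gamma_1\bs G$. It is homotopy equivalent to the product of
a graph and $\operatorname{SO}(3)$, so its second real homology vanishes. The
elliptic curve is thus null-homologous over $\RR$ in $Q_1\cong U_1'$, and hence
in $X$.
\end{remark}

\subsection{Proof of Corollary~\ref{c:all}}
Take $\Pi$ to be trivial, and pull $\cF$ back to $X\times\PP^{n-3}$. The resulting
foliation is regular and has no compact leaf. A proper closed analytic subset of
the product meets some slice $X\times\{p\}$ in a proper analytic subset. A
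transverse projective structure on its complement would restrict to this slice,
contradicting Theorem~\ref{t:main}(i).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Foliations with dense leaves}\label{s:dense}
In this section we prove Theorem~\ref{t:dense}. We take $m=3$ and fix a
torsion-free cocompact Fuchsian group $\Phi$. The quotient of its domain of
discontinuity is a disjoint union $\Sigma_+\sqcup\Sigma_-$. The symbols $A$ and $J$
now refer to $\Phi$. Put
\begin{align*}
 U_\pm=\{(u,w)\in E_{\Sigma_\pm}:|w|<\delta\},\qquad U=U_+\sqcup U_-,
\end{align*}
where $\delta>0$ will be chosen small. This is a neighborhood of $A$. The sets
$U_\pm\setminus A$ are connected by Lemma~\ref{l:thin}, and the closure of each of
them contains $J$ by Proposition~\ref{p:model}. Consequently,
\begin{align}\label{e:neck}
 U'\text{ is connected.}
\end{align}
We will use copies of $U'$ as necks joining the leaves of two foliations. The
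foliation of $Q$ itself plays no further role, and the transverse coordinate will be
called $z$.

\subsection{Two lattices}
Let $H\subset G$ be the group of maps $z\mapsto cz$, which we identify with $\CC^*$.

\begin{lemma}\label{l:lattices}
There are cocompact lattices $\Gamma_-\subset\Gamma_+$ in $G$, a real number
$\nu>1$, and a conjugate $H'$ of $H$ which does not fix $\infty$, such that
\begin{align*}
 H\cap\Gamma_+=\langle-1,\nu\rangle,\qquad
 H\cap\Gamma_-=\langle\nu^2\rangle,
\end{align*}
and such that $H'\cap\Gamma_+=H'\cap\Gamma_-$ is cocompact in $H'$.
\end{lemma}

\begin{proof}
Let $\cW$ be the group generated by the reflections $r_1,\ldots,r_{12}$ in the
faces $F_1,\ldots,F_{12}$ of a regular right-angled dodecahedron
$\cD\subset\cH^3$. By Poincar\'e's polyhedron theorem, the translates of $\cD$ tile
$\cH^3$, the group $\cW$ acts simply transitively on the tiles, and there is a
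homomorphism $\epsilon:\cW\to(\ZZ/2)^{12}$ sending $r_i$ to the basis vector $e_i$.

Number the faces so that one edge is $F_1\cap F_2$, with endpoints on $F_3$ and
$F_4$, and the opposite edge is $F_5\cap F_6$, with endpoints on $F_7$ and $F_8$.
These eight faces are distinct, since no two of $F_1,\ldots,F_4$ are opposite. Let
$\ell$ and $\ell'$ be the geodesics containing the two edges. The group
$\langle r_1,r_2\rangle\times\langle r_3,r_4\rangle$ preserves $\ell$, and its
translates of $\cD$ cover a neighborhood of $\ell$. It is therefore the full
stabilizer of $\ell$ in $\cW$. Its orientation-preserving elements which fix both
ends of $\ell$ form the group generated by the half-turn $r_1r_2$ and the
translation $r_3r_4$. The same statements hold for $\ell'$.

Choose the coordinate $z$ so that these two elements are $z\mapsto-z$ and
$z\mapsto\nu z$, with $\nu>1$. Let $H'$ be the subgroup of $G$ fixing both ends of
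$\ell'$. Distinct axes of loxodromic elements of a discrete group have no common
endpoint, so $H'$ does not fix $\infty$. Set
\begin{align*}
 \Gamma_-=\ker\epsilon,\qquad
 \Gamma_+=\epsilon^{-1}\langle e_1+e_2,\ e_3+e_4\rangle.
\end{align*}
These groups preserve orientation and have finite index in $\cW$. Their
intersections with $H$ are as stated, and both meet $H'$ in
$\langle(r_7r_8)^2\rangle$.
\end{proof}

Let $O'\subset\PP^1$ be the complement of the two fixed points of $H'$. Choose
$g_1\in G$ with $g_1(0)\in\CC^*$. The set $H'\Gamma_+Hg_1$ has measure zero in $G$,
so we can choose $g_2$ outside it with $g_2(0)\in O'$. The cosets $Hg_1$ and $H'g_2$
project to disjoint embedded elliptic curves $T_1^\pm$ and $T_2^\pm$ in the compact
threefold $\Gamma_\pm\bs G$. The map $g\mapsto g(0)$ gives identifications
\begin{align*}
 T_1^\pm=(H\cap\Gamma_\pm)\bs\CC^*,\qquad
 T_2^\pm=(H'\cap\Gamma_\pm)\bs O'.
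\end{align*}
By Lemma~\ref{l:lattices}, for any $c\in\CC^*$ and $h\in H'$ the maps
\begin{align}\label{e:theta}
 \theta_1(z)=cz^2,\qquad \theta_2(z)=h^{-1}(z)
\end{align}
induce isomorphisms $T_k^+\to T_k^-$. We use them to write $T_k$ for both curves.
The parameters $c$ and $h$ will be specified in Subsection~\ref{ss:holonomy}.

\subsection{The two halves}
We next enlarge $\Gamma_\pm\bs G$ to make room for the necks. The construction is
the same for both signs, so we omit them in this subsection.

Choose holomorphic $1$-forms $\phi_1,\phi_2$ on $\Sigma$ with no common zero. The
sections
\begin{align*}
 s=(\phi_1,\phi_2,0),\qquad s'=(0,\phi_1,\phi_2)
\end{align*}
of $V=K_\Sigma^{\oplus3}$ are linearly independent at every point. Let $V^\circ$ be
the complement in $V$ of the line subbundle $\CC s$. With $(a,b)$ as in
\eqref{e:borel}, the stabilizer $B$ of $0$ acts on $V^\circ$ by $y\mapsto ay+bs$.
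This makes $V^\circ$ a holomorphic principal $B$-bundle over the compact ruled
surface of lines in $V/\CC s$. The associated bundle
\begin{align*}
 P=(\Gamma\bs G)\times_BV^\circ
\end{align*}
is a compact complex manifold of dimension five, with a submersion to $\Sigma$.
Define
\begin{align*}
 Z=P\times_\Sigma\overline{\cA}_\Sigma,\qquad
 \widetilde Z=(G\times_BV^\circ)\times_\Sigma\overline{\cA}_\Sigma.
\end{align*}
Then $Z$ is compact of dimension six, and $\widetilde Z\to Z$ is a Galois covering
with group $\Gamma$. The map
\begin{align*}
 z:\widetilde Z\longrightarrow\PP^1,\qquad ([g,y],u)\longmapsto g(0),
\end{align*}
is a $\Gamma$-equivariant fiber bundle with connected fiber
$V^\circ\times_\Sigma\overline{\cA}_\Sigma$. It defines a regular foliation of $Z$.

\begin{lemma}\label{l:necks}
For sufficiently small $\delta$, the formula
\begin{align*}
 (g,u,w)\longmapsto\bigl([g,s'+w],u\bigr)
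\end{align*}
defines a holomorphic open embedding of $(T_1^\pm\sqcup T_2^\pm)\times U_\pm$ in
$Z_\pm$. The foliation pulls back to the one defined by projection to the first
factor.
\end{lemma}

\begin{proof}
The map $g\mapsto g(0)$ identifies $Hg_1$ with $\CC^*$ and $H'g_2$ with $O'$. Thus
these cosets are local sections of $G\to G/B$, and they trivialize
$G\times_BV^\circ$ over $\CC^*$ and $O'$. It follows that
\begin{align*}
 (T_1\sqcup T_2)\times V^\circ\longrightarrow P,\qquad (g,y)\longmapsto[g,y],
\end{align*}
is a local biholomorphism over $\Sigma$, and that $z$ pulls back to the coordinate
$g(0)$ on the first factor. Since $B$ acts freely on $V^\circ$ and preserves the
fibers over $\Sigma$, this map is injective on the compact set
$(T_1\sqcup T_2)\times s'(\Sigma)$. It is therefore injective on a neighborhood of
that set. Taking the fiber product with $\cA_\Sigma$ proves the lemma.
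\end{proof}

\subsection{Gluing the halves}
Lemma~\ref{l:necks} and the identifications \eqref{e:theta} give open embeddings
\begin{align*}
 \psi_k:T_k\times U\longrightarrow Z_+\sqcup Z_-,\qquad k=1,2,
\end{align*}
with disjoint images. Let $M$ be obtained by surgery along both of them. It is a
compact complex manifold of dimension six. It is covered by the two open sets
$T_k\times U'$ and the two open sets
\begin{align*}
 M_\pm=Z_\pm\setminus\bigl(\psi_1(T_1\times A)\cup\psi_2(T_2\times A)\bigr).
\end{align*}
Foliate $T_k\times U'$ by the slices $\{\tau\}\times U'$. This agrees with the
foliations of $M_\pm$ on the overlaps, so we obtain a regular foliation $\cF$ of
$M$.

Let $\widetilde M_\pm\subset\widetilde Z_\pm$ be the preimage of $M_\pm$. Its
complement meets every fiber of $z$ in a thin set. By Lemma~\ref{l:thin},
\begin{align}\label{e:dev}
 z:\widetilde M_\pm\longrightarrow\PP^1
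 \quad\text{is a surjective submersion with connected fibers.}
\end{align}
The leaves in $M_\pm$ thus correspond to the orbits of $\Gamma_\pm$ on $\PP^1$. All
orbits of a cocompact lattice are dense, so every leaf in $M_\pm$ is dense in
$M_\pm$.

By \eqref{e:neck}, a leaf of $\cF$ which meets $T_k\times U'$ contains a whole
slice, so it meets both $M_+$ and $M_-$. A leaf which meets one of $M_\pm$ is dense
there, so it meets $T_1\times U'$. Hence every leaf is dense in $M_+\cup M_-$,
which is dense in $M$. This proves Theorem~\ref{t:dense}(i), and it also shows that
$M$ is connected.

It follows that the only nonempty open union of leaves is $M$, and that no proper
closed analytic subset contains a leaf. In view of Lemma~\ref{l:schwarz}(ii), part
(ii) reduces to excluding a transverse projective structure on all of $M$. Suppose
there is one. By \eqref{e:dev} and Lemma~\ref{l:schwarz}(i), the map $z$ is a chart
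of this structure on both $\widetilde M_+$ and $\widetilde M_-$. By \eqref{e:neck}
and the same lemma, the structure on $T_1\times U'$ is pulled back from $T_1$. Both
$z$ and $cz^2$ would then be projective coordinates on $T_1$, which is impossible.
This proves Theorem~\ref{t:dense}(ii).

\subsection{The holonomy}\label{ss:holonomy}

\begin{lemma}\label{l:holonomy}
Let $\gamma\in\Gamma_-$ and put $F(z)=h\gamma(cz^2)$. If $z_0\in\CC^*\cap O'$ is a
fixed point of $F$, then the germ of $F$ at $z_0$ is the holonomy of a loop in a
leaf of $\cF$.
\end{lemma}

\begin{proof}
Start at a point of $\widetilde M_+$ over $z_0$. By \eqref{e:dev}, any two points of
$\widetilde M_\pm$ over the same point of $\PP^1$ are joined by a path in the fiber,
and such a path preserves the transverse coordinate $z$. Since $z_0\in\CC^*$, we
can move in the fiber to the lift of the first neck given by $Hg_1$. Crossing a
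slice of $T_1\times U'$ leads to a point of $\widetilde M_-$ over $cz_0^2$, and
changes the transverse coordinate by $\theta_1$. Next apply the deck transformation
$\gamma$, which does not change the point of $M$. We are now over
$\gamma(cz_0^2)=h^{-1}(z_0)$, which lies in $O'$. Move in the fiber to the lift of
the second neck given by $H'g_2$, and cross it backwards. This changes the
coordinate by $\theta_2^{-1}=h$ and leads to a point of $\widetilde M_+$ over
$z_0$. Returning in the fiber to the starting point closes the loop.
\end{proof}

It remains to choose $\gamma$, $h$ and $c$. Put
\begin{align*}
 \xi_0=\frac\lambda2,\qquad \kappa=\frac\lambda2-\frac{\lambda^2}4.
\end{align*}
Both numbers are nonzero. The polynomial $\xi\mapsto\xi^2+\kappa$ fixes $\xi_0$,
and a translation conjugates its germ there to the germ of $\lambda z+z^2$ at the
origin.

The group $H'$ acts simply transitively on $O'$, and $\infty\in O'$. For $g$ in the
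Zariski-open set $\{g\in G:g(\infty)\in O'\}$, there is therefore a unique
$h_g\in H'$ such that $h_gg$ fixes $\infty$. Write
\begin{align*}
 h_gg(z)=p(g)z+q(g),\qquad p(g)\neq0.
\end{align*}
The algebraic function $q$ is nonconstant, as one sees by taking $g$ to be a
translation. Since $\Gamma_-$ is Zariski dense in $G$, we can choose
$\gamma\in\Gamma_-$ in this open set so that $q=q(\gamma)$ avoids any given finite
set of values. In particular, we can arrange that
\begin{align*}
 z_0=\frac{\xi_0q}{\kappa}\in\CC^*\cap O'.
\end{align*}
Take $h=h_\gamma$, $p=p(\gamma)$ and $c=\kappa/(pq)$. Then $F(z)=pcz^2+q$. In the
coordinate $\xi=pcz$, the map $F$ becomes $\xi\mapsto\xi^2+\kappa$, and $z_0$
becomes $\xi_0$. Lemma~\ref{l:holonomy} gives Theorem~\ref{t:dense}(iii), which
completes the proof.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Questions}\label{s:questions}
We end with three problems that our method does not settle.

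\begin{enumerate}
\item \emph{Dense leaves in low dimension.}
Is there a regular foliation of a compact complex threefold whose leaves are all
dense and which has no transverse projective structure? We do not know whether the
dimension in Theorem~\ref{t:dense} is optimal.

\item \emph{Compact leaves.}
The leaf in Theorem~\ref{t:dense}(iii) is dense. Can a Cremer germ occur in the
holonomy of a compact leaf of a regular foliation on a compact complex manifold?

\item \emph{Realization of pseudogroups.}
Consider a transversely holomorphic foliation of complex codimension one on a
closed real manifold. Is its holonomy pseudogroup always equivalent to that of a
regular foliation on a compact complex manifold?
\end{enumerate}

\end{document}
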